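\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{prop}{section}

\DeclareMathOperator{\h}{ht}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\supp}{supp}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fP}{\mathfrak{P}}

\title{Super approximation over function fields --- square-free moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Gamma$ be a finitely generated group of matrices over a global function field, and suppose that the identity component of its Zariski closure is semisimple. We prove that the reductions of $\Gamma$ modulo all square-free ideals form a family of expanders. Nothing is assumed about the characteristic or about the degrees of the prime factors. The proof rests on a height argument showing that the traces of a random walk escape from every subring of large codimension.
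\end{abstract}

\section{Introduction}

\subsection{Congruence quotients}

Let $\Gamma$ be a group generated by a finite symmetric set $X$, let $\mu$ be the uniform probability measure on $X$, and let $Q$ be a finite quotient of $\Gamma$. The graph $\Cay(Q,X)$ is an {\it $\epsilon$-expander} if all eigenvalues of convolution by $\mu$ on the functions of mean zero on $Q$ are at most $1-\epsilon$. A collection of quotients is a {\it family of expanders} if one $\epsilon>0$ serves for all of them. This property does not depend on $X$.

A group of matrices comes with a natural collection of finite quotients, namely its reductions modulo ideals. {\it Super approximation} is the assertion that these are expanders. In characteristic zero, work of Bourgain--Gamburd \cite{BG}, Bourgain--Gamburd--Sarnak \cite{BGS}, and Varj\'u \cite{Va} led to the following theorem of Salehi Golsefidy and Varj\'u.

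\begin{theorem}[\cite{SGV}]\label{thm:SGV}
Let $\Gamma\le\GL_d(\mathbb Z[1/N])$ be finitely generated, and suppose that the identity component of its Zariski closure is perfect. Then the reductions of $\Gamma$ modulo the square-free integers prime to $N$ form a family of expanders.
\end{theorem}

\subsection{Function fields}

The corresponding problem in positive characteristic has, to our knowledge, remained open even for subgroups of $\SL_2(\F_p[t])$ and prime moduli. There are two new difficulties. The residue fields have subfields, so a random walk might be trapped in a subgroup such as $\SL_2(\F_{q})\le\SL_2(\F_{q^2})$. Also, arbitrarily many primes have isomorphic residue fields, so the quotient by a square-free modulus may have many diagonal subgroups.

Earlier results restrict the moduli so as to avoid these subgroups:
\begin{itemize}
\item Bradford \cite{Bra} proved expansion for non-elementary subgroups of $\SL_2(\F_p[t])$ modulo irreducible polynomials whose degrees have no small prime factor.
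\item Longo and Salehi Golsefidy \cite{LSG} treated Zariski-dense subgroups of simply connected, absolutely almost simple groups over $\F_p(t)$, with $p>5$ and trace field $\F_p(t)$. Their moduli are square-free, and the degrees of the irreducible factors must be distinct and have no small prime factor.
\end{itemize}
There are also expansion theorems that hold for most generating sets, most primes, or most specializations \cite{BGGT,BB2,AG}. Here we remove all the restrictions in the list above, and allow no exceptional moduli.

\begin{theorem}\label{thm:main}
Let $K$ be a global function field and let $\cO\subseteq K$ be the ring of functions that are regular outside a finite nonempty set of places. Let $\Gamma\le\GL_d(\cO)$ be finitely generated, and suppose that the identity component of its Zariski closure is semisimple. Then the images of $\Gamma$ in $\GL_d(\cO/\ff)$, where $\ff$ ranges over all nonzero square-free ideals of $\cO$, form a family of expanders.
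\end{theorem}

In particular, every element of $\Gamma$ is congruent modulo $\ff$ to a word of length $O(\log|\cO/\ff|)$. We do not treat moduli with repeated prime factors, or perfect groups that are not semisimple.

\subsection{Escape from subgroups}\label{sec:setup}

Theorems of Pink reduce Theorem \ref{thm:main} to the following setting. For $1\le j\le s$, let $K_j$ be a global function field of characteristic $p$, let $\cO_j$ be the ring of functions that are regular outside a finite nonempty set $\Sigma_j$ of places, and let $\G_j\subseteq\SL_d$ be a simply connected semisimple group scheme over $\cO_j$ with absolutely almost simple fibers. A {\it prime} is a maximal ideal $\fp$ of $\prod_j\cO_j$. It belongs to one factor $\cO_j$ and has a residue field $k_\fp$. We put $\deg\fp=[k_\fp:\F_p]$ and $G_\fp=\G_j(k_\fp)$. For a finite set $I$ of primes, let $G_I=\prod_{\fp\in I}G_\fp$. We say that $\Gamma\le\prod_j\G_j(\cO_j)$ has {\it strong approximation} if the reduction map $\pi_I:\Gamma\to G_I$ is onto for every $I$.

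\begin{theorem}\label{thm:escape}
Suppose that $\Gamma$ has strong approximation and is generated by a finite symmetric set $X$ containing $1$. Let $(\gamma_n)$ be the simple random walk on $\Gamma$. There are $c,C>0$ such that, if $I$ is a finite set of primes of degree at least $C$, then
\[
\Pr\bigl(\pi_I(\gamma_n)\in gH\bigr)\le[G_I:H]^{-c}
\]
for every subgroup $H\le G_I$, every $g\in G_I$, and every $n\ge\log|G_I|$.
\end{theorem}

Our starting point is the argument by which Avni and Gelander \cite{AG} prove their probabilistic super approximation theorem, and whose origins lie in \cite{BG}. In that argument, generation of the finite quotient is certified by the non-vanishing of a polynomial. On words of length $\ell$ the certificate has height $O(\ell)$, so it survives reduction. The short words that reduce into a proper subgroup are therefore algebraically degenerate, and a random walk rarely produces such words.

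In characteristic $p$ no fixed polynomial can certify generation, because the subfield subgroups do not lie in a hypersurface of bounded degree. We use a certificate that grows with $\ell$. It is a basis of the function field over $\F_p(z)$, where $z$ is itself a linear combination of traces of the words in question. Kneser's theorem for field extensions provides such a basis among the products of boundedly many traces. The basis has about $\ell$ elements, each of height $O(\ell)$, but we will see that the loss on reduction is only $O(\ell)$. This handles subfields and diagonals at once.

To pass from Theorem \ref{thm:escape} to expansion we follow the scheme of \cite{BGS,Va}, modified so that subfields and repeated factors cause no difficulty.

Unless stated otherwise, constants depend only on the rings $\cO_j$, the schemes $\G_j$, and the set $X$. A prime is {\it large} if its degree exceeds a suitable constant; this excludes finitely many primes.

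\section{Non-concentration}

Throughout this section, $\Gamma$ and $X$ are as in Theorem \ref{thm:escape}.

\subsection{Heights}

Let $(K,\cO,\Sigma)$ be one of the triples $(K_j,\cO_j,\Sigma_j)$. We identify a place $v$ with its normalized valuation, and measure degrees over $\F_p$. For $x\in K^\times$ and $m\ge0$, put
\[
\h(x)=\sum_v\max\{0,-v(x)\}\deg v,
\qquad
\cO^{\le m}=\{y\in\cO: v(y)\ge-m\text{ for all }v\in\Sigma\}.
\]
We use the following standard facts.
\begin{enumerate}
\item[(H1)] $\cO^{\le m}$ is an $\F_p$-space of dimension $O(m+1)$, and $\cO^{\le m}\cO^{\le m'}\subseteq\cO^{\le m+m'}$.
\item[(H2)] The primes containing a nonzero $x\in\cO^{\le m}$ have total degree at most $\h(x)=O(m)$.
\item[(H3)] If $x$ is not constant then $[K:\F_p(x)]=\h(x)$. If $x$ is not a $p$-th power, this extension is separable.
\end{enumerate}
By (H1), a fixed regular function on $\G_j$ maps $X^\ell$ into $\cO_j^{\le m}$ with $m=O(\ell)$.

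\subsection{Generating subspaces}

For subspaces $U,V$ of a commutative algebra, $UV$ denotes the span of the products, and $U^k$ is defined accordingly. Kneser's theorem for field extensions says the following. If $U,V$ are nonzero finite-dimensional $E$-subspaces of a field $F\supseteq E$, then either $\dim UV\ge\dim U+\dim V-1$, or $UV$ is stable under multiplication by a subfield strictly containing $E$. It is due to \cite{HLX} for separable extensions and to \cite{BSZ} in general.

\begin{lemma}\label{lem:kneser}
Let $F/E$ be a finite extension, and let $U\subseteq F$ be an $E$-subspace that contains $1$ and generates $F$. If $k\ge2[F:E]/\dim U$, then $U^k=F$.
\end{lemma}

\begin{proof}
Suppose not. The stabilizer $E'=\{x: xU^k\subseteq U^k\}$ is a field with $E\subseteq E'\subsetneq F$. Let $V=E'U$, so that $V^k=U^k$. Since $U$ generates $F$, the dimension $e=\dim_{E'}V$ is at least $2$. For $i\le k$, a field that stabilizes $V^i$ also stabilizes $V^k$, so it lies in $E'$. Kneser's theorem over $E'$ gives $\dim_{E'}V^k\ge k(e-1)+1>ke/2$. Hence $\dim_EU^k>\frac k2\dim_EU\ge[F:E]$, which is impossible.
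\end{proof}

Let $(F_a,R_a)$, $1\le a\le t$, be a fixed list of pairs taken from the $(K_j,\cO_j)$, with repetitions allowed. Put
\[
\cF=\prod_aF_a,\qquad\cR=\prod_aR_a,\qquad\cR^{\le m}=\prod_aR_a^{\le m}.
\]
For $W\subseteq\cF$, we write $W_a$ for its projection to $F_a$. The next proposition is the main step of the paper. It is a relative of Castelnuovo's bound, by which a curve of degree $m$ that spans a projective space of dimension proportional to $m$ has arithmetic genus $O(m)$.

\begin{prop}\label{prop:ring}
For every $\delta>0$ there is $C_\delta$ with the following property. Let $m\ge C_\delta$ be an integer, and let $W\subseteq\cR^{\le m}$ be an $\F_p$-subspace containing $1$ such that:
\begin{enumerate}
\item \label{it:dim} $\dim W_a\ge\delta m$ for every $a$.
\item \label{it:gen} $W_a$ generates the field $F_a$ for every $a$.
\item \label{it:graph} For $a\ne b$, there is no field isomorphism $\sigma:F_a\to F_b$ with $w_b=\sigma(w_a)$ for all $w\in W$.
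\end{enumerate}
Then, for every ideal $\ff$ of finite index in $\cR$, the image of the ring $\F_p[W]$ in $\cR/\ff$ has codimension at most $C_\delta m$.
\end{prop}

\begin{proof}
In this proof, constants may depend on $\delta$.

We first choose a base field. Fix $a$. For each of the finitely many places $v$ at which elements of $R_a$ may have poles, let $n_v$ be the number of negative values that $v$ takes on $W_a$. The condition $v(x)\ge0$ has codimension at most $n_v\deg v$ in $W_a$, and a function without poles is constant. By \eqref{it:dim}, there is therefore a place $v_a$ with $n_{v_a}\gg m$.

The elements $w\in W$ for which $v_a(w_a)$ is not among the $t$ smallest values of $v_a$ on $W_a$ form a subspace of codimension at least $t$. Since $tp^{-t}<1$, some $z\in W$ avoids these subspaces for all $a$. Each $z_a$ has a pole, so $\cF$ is an algebra over the field $E=\F_p(z)$. By (H3),
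\[
n:=\dim_E\cF=\sum_a\h(z_a)=O(m).
\]
Let $U$ be the $E$-span of $W$. On $W_a$, the valuation $v_a$ takes at least $n_{v_a}-t$ values in the interval $[v_a(z_a),-1]$. These values are distinct modulo $v_a(z_a)\mathbb Z$, which is the value group of $\F_p(z_a)$. Elements having these values are thus independent over $E$, and $\dim_EU_a\gg m$. By \eqref{it:gen} and Lemma \ref{lem:kneser}, there is $k_0=O(1)$ such that $V=U^{k_0}$ projects onto every $F_a$.

Next we separate the factors. Let $a\ne b$, and suppose that every element of $V^2$ whose $a$-coordinate vanishes also has vanishing $b$-coordinate. Then $x_a\mapsto x_b$, for $x\in V^2$, is a well-defined additive surjection $F_a\to F_b$. It is multiplicative, because $V\subseteq V^2$ and $V_a=F_a$. This contradicts \eqref{it:graph}. So there is $e_{ab}\in V^2$ whose $a$-coordinate is zero and whose $b$-coordinate is not. The space $V\prod_{a\ne b}e_{ab}$ is the whole factor $F_b$ of $\cF$. Hence $U^k=\cF$ for $k=2tk_0$. In particular, $\cF$ has an $E$-basis
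\[
b_1,\dots,b_n\in\F_p[W]\cap\cR^{\le km}.
\]

Finally we count dimensions. For $N\ge1$, let $\mathcal L_N\subseteq\cR$ consist of the elements $x$ such that
\[
v(x_a)\ge N\min\{v(z_a),0\}-km
\]
for every $a$ and every place $v$ at which $R_a$ allows poles. This is a product of Riemann--Roch spaces of effective divisors of total degree $Nn+O(m)$, so
\[
\dim_{\F_p}\mathcal L_N\le Nn+O(m),
\]
uniformly in $N$. The $Nn$ elements $z^eb_i$ with $0\le e<N$ are independent over $\F_p$ and lie in $\mathcal L_N\cap\F_p[W]$. This intersection therefore has codimension $O(m)$ in $\mathcal L_N$. For large $N$, the Riemann--Roch theorem shows that $\mathcal L_N\to\cR/\ff$ is onto, and the proposition follows.
\end{proof}

\subsection{Walks on algebraic groups}

We need the following case of a theorem of Becker and Breuillard.

\begin{theorem}[{\cite[Theorem 1.3]{BB1}}]\label{thm:BB}
Let $L$ be a global function field, let $\mathbf G\subseteq\SL_{2d}$ be a connected semisimple $L$-group, and let $\varphi:\Gamma\to\mathbf G(L)$ be a homomorphism with Zariski-dense image. For every proper closed subvariety $V\subset\mathbf G$ and every $\ell\ge1$,
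\[
\Pr\bigl(\varphi(\gamma_\ell)\in V\bigr)\le(1+\dim V)^{1/2}\deg(V)\,e^{-c_0\ell},
\]
where $c_0>0$ depends only on $d$ and $|X|$.
\end{theorem}

The theorem in \cite{BB1} is stated over local fields of any characteristic, and we apply it to a completion of $L$. Its rate is a constant depending on the dimension, times one minus the largest mass that a step gives to a coset of a proper algebraic subgroup. Since $1\in X$, the second factor is at least $1/|X|$.

For $g\in\Gamma$, write $g_j$ for its component in $\G_j(\cO_j)$.

\begin{lemma}\label{lem:dense}
The image of $\Gamma$ in each $\G_j(K_j)$ is Zariski dense. Moreover, the group $\{(\sigma(g_i),g_j):g\in\Gamma\}$ is Zariski dense in the $L$-group $\G_i^\sigma\times\G_j$ in each of the following cases:
\begin{enumerate}
\item \label{it:diff} $i\ne j$, $L=K_j$, and $\sigma:K_i\to K_j$ is an isomorphism.
\item \label{it:same} $i=j$, $L$ is the Galois closure of a finite separable extension $K_j/E$, and $\sigma:K_j\to L$ is an $E$-embedding other than the inclusion.
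\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=|k_\fp|$ and let $D$ be the dimension of the fiber at $\fp$. The group $G_\fp$ has at least $(q-1)^D$ elements. A polynomial of bounded degree over $\overline{k_\fp}$ that is nonzero on the fiber vanishes at $O(q^{D-1})$ of them. So, for large $\fp$, it does not vanish on all of $G_\fp$. A nonzero regular function on the generic fiber has nonzero reduction at almost all primes, and the first claim follows from strong approximation.

For the second claim, we note that there are infinitely many places $\fP$ of $L$ for which $\fp=\sigma^{-1}(\fP)$ and $\fq=\fP\cap K_j$ are distinct primes. This is clear in Case \ref{it:diff}. In Case \ref{it:same}, it holds for almost all $\fP$ lying over places of $E$ that split completely in $L$, and there are infinitely many of these by Chebotarev's theorem.

Suppose that a nonzero regular function over $L$ vanishes on the group in question. Its reduction modulo such a $\fP$ vanishes on $G_\fp\times G_\fq$, by strong approximation. Applying the first paragraph to one variable at a time, we see that this is impossible when $\deg\fP$ is large.
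\end{proof}

\subsection{Traces}

Let $\Omega$ be the set of all roots of $\G_j$ of one given length. There is a unique regular class function on $\G_j$ whose restriction to a maximal torus is $\sum_{\alpha\in\Omega}\alpha$. Indeed, on the split form this is an integral combination of characters of representations. It is invariant under all automorphisms, so it descends to $\G_j$. We call it a {\it trace}. Traces are nonconstant and factor through the adjoint group. In simply laced types, the trace differs by a constant from the trace of the adjoint representation. We separate the root lengths in order to include the characteristics $2$ and $3$.

Over an algebraically closed field of characteristic $p$, traces have two properties, both checked on a maximal torus:
\begin{enumerate}
\item[(T1)] If $\tau,\tau'$ are the two traces of a group with two root lengths, and $q,q'$ are powers of $p$, then $\tau^q\ne\tau'^{q'}$. This holds because a long root is not proportional to a short one.
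\item[(T2)] An isogeny between almost simple groups pulls back each trace to $\tau^q$, for some trace $\tau$ and some power $q\ge1$ of $p$. This holds because an isogeny matches the roots of the two groups up to powers of $p$, compatibly with the Weyl groups.
\end{enumerate}

List the traces of all the groups $\G_j$ as $\tau_1,\dots,\tau_t$, where $\tau_a$ is a function on $\G_{j(a)}$. We use the notation of Proposition \ref{prop:ring} with $(F_a,R_a)=(K_{j(a)},\cO_{j(a)})$. The traces define maps
\[
\tau:\Gamma\to\cR,\qquad
\tau_I:G_I\to\cR_I:=\prod_a\ \prod_{\fp\in I\text{ belonging to }\cO_{j(a)}}k_\fp,
\]
which are compatible with the quotient map $\cR\to\cR_I$. Subrings are assumed to contain $1$, and codimensions are taken over $\F_p$.

\begin{prop}\label{prop:trace}
There is a constant $C_1$ such that, if $\ell\ge C_1$ and $B\subseteq\cR_I$ is a subring of codimension greater than $C_1\ell$, then
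\[
\Pr\bigl(\tau_I(\pi_I(\gamma_\ell))\in B\bigr)\le e^{-c_0\ell/2}.
\]
\end{prop}

\begin{proof}
Let $Y=\{g\in X^\ell:\tau_I(\pi_I(g))\in B\}$, and assume that
\begin{equation}\label{eq:Y}
\Pr(\gamma_\ell\in Y)>e^{-c_0\ell/2}.
\end{equation}
Let $W$ be the $\F_p$-span of $1$ and $\tau(Y)$. Then $W\subseteq\cR^{\le m}$, where $m$ is a constant multiple of $\ell$. By Theorem \ref{thm:BB}, each level set of $\tau_a$ has probability $O(e^{-c_0\ell})$. Hence $|\tau_a(Y)|\gg e^{c_0\ell/2}$, and so $\dim W_a\ge\delta m$ for a constant $\delta>0$.

Let $q_a$ be the largest power of $p$ such that all elements of $W_a$ are $q_a$-th powers in $F_a$, and put
\[
W'=\bigl\{(w_a^{1/q_a})_a:w\in W\bigr\}.
\]
The space $W'_a$ has dimension at least $\delta m$ and lies in $R_a^{\le m/q_a}$, so $q_a=O(1)$ by (H1). The map $(x_a)\mapsto(x_a^{q_a})$ is an automorphism of $\cR_I$, which is a product of finite fields. Therefore $W'$ reduces into a subring of the same codimension as $B$. If $C_1$ is large enough, $W'$ must violate Condition \ref{it:gen} or Condition \ref{it:graph} of Proposition \ref{prop:ring}.

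Suppose that $W'_a$ generates a proper subfield $E$ of $F_a$. By the choice of $q_a$ and (H3), the extension $F_a/E$ is finite and separable. Choose $\sigma$ as in Case \ref{it:same} of Lemma \ref{lem:dense}. Since $W_a\subseteq E$, we have
\[
\sigma(\tau_a(g))=\tau_a(g)\qquad(g\in Y).
\]
As $\tau_a$ is nonconstant, this places the image of $Y$ in a proper subvariety of $\G_{j(a)}^\sigma\times\G_{j(a)}$.

Suppose instead that Condition \ref{it:graph} fails, for $a\ne b$ and $\sigma:F_a\to F_b$. Then
\[
\sigma(\tau_a(g))^{q_b}=\tau_b(g)^{q_a}\qquad(g\in Y).
\]
If $j(a)=j(b)$ and $\sigma$ is the identity, this equation defines a proper subvariety of $\G_{j(a)}$, by (T1). Otherwise it defines a proper subvariety of $\G_{j(a)}^\sigma\times\G_{j(b)}$, and Lemma \ref{lem:dense} applies to this product. Here, when $j(a)=j(b)$, we use that an automorphism of a global function field has finite order, and take $E$ to be its fixed field.

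In every case, $Y$ maps into a proper subvariety of bounded degree in a semisimple group in which $\Gamma$ is Zariski dense. Theorem \ref{thm:BB} gives $\Pr(\gamma_\ell\in Y)=O(e^{-c_0\ell})$. This contradicts \eqref{eq:Y} when $C_1$ is large.
\end{proof}

\subsection{Finite groups of Lie type}

For large $\fp$, the group $G_\fp$ is perfect, its center has bounded order, and the quotient $S_\fp$ by the center is simple. We regard $S_\fp$ as a subgroup of the adjoint group. There is a constant $0<\kappa<1$ such that, for all large $\fp$:
\begin{enumerate}
\item[(F1)] Every nontrivial irreducible complex representation of $G_\fp$ has dimension at least $|G_\fp|^\kappa$ \cite{LS}. Consequently, a proper subgroup of $G_I$ has index at least $\min_{\fp\in I}|G_\fp|^\kappa$.
\item[(F2)] If $\chi$ is a nontrivial irreducible character of $S_\fp$ and $u\ne1$, then $|\chi(u)|\le|S_\fp|^{-\kappa}\chi(1)$ \cite{Gl}.
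\item[(F3)] If $A$ generates $S_\fp$, then $A^3=S_\fp$ or $|A^3|\ge|A|^{1+\kappa}$ \cite{PS}; see also \cite{BGT}.
\end{enumerate}

\begin{lemma}\label{lem:subgroups}
There is a constant $D$ such that, for large $\fp$, every proper subgroup $H<G_\fp$ satisfies one of the following:
\begin{enumerate}
\item \label{it:struct} Some polynomial of degree at most $D$ over $\overline{k_\fp}$ vanishes on $H$, but not on the whole fiber at $\fp$.
\item \label{it:subfield} $\tau_{\{\fp\}}(H)$ lies in a subring of $\cR_{\{\fp\}}$ of codimension at least $\frac12\deg\fp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathbf H$ be the adjoint group of the geometric fiber, and let $\overline H$ be the image of $H$ in it. By Larsen and Pink \cite[Theorem 0.5]{LP}, there are two possibilities. Either $\overline H$ lies in a proper algebraic subgroup defined by equations whose degree is bounded in terms of the root system, or there is a Steinberg endomorphism $\Phi$ of $\mathbf H$ with
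\[
[\mathbf H^\Phi,\mathbf H^\Phi]\subseteq\overline H\subseteq\mathbf H^\Phi.
\]
The first possibility gives \eqref{it:struct}. Consider the second.

If $\Phi$ is of Suzuki or Ree type, it interchanges the root lengths. By (T2), the two traces then satisfy a relation $\tau_b=\tau_a^q$ on $H$. This relation defines a subring of $k_\fp\times k_\fp$ of codimension $\deg\fp$.

Otherwise, $\Phi$ is the Frobenius map of a form of $\mathbf H$ over some field $\F_q$, and all traces of $H$ lie in $\F_q\cap k_\fp$. If this is a proper subfield of $k_\fp$, we obtain \eqref{it:subfield}. If not, then $q\ge|k_\fp|$, so $|H|\gg q^{\dim\mathbf H}\gg|G_\fp|$. For large $\fp$, this contradicts (F1).
\end{proof}

\begin{lemma}\label{lem:iso}
Let $\fp,\fq$ be large primes and let $\varphi:S_\fp\to S_\fq$ be an isomorphism. For every trace $\tau_b$ on $S_\fq$, there are a trace $\tau_a$ on $S_\fp$ and a field isomorphism $\iota:k_\fp\to k_\fq$ such that $\tau_b\circ\varphi=\iota\circ\tau_a$.
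\end{lemma}

\begin{proof}
Embed both residue fields in $\overline{\F_p}$. We use the description of the isomorphisms and automorphisms of simple groups of Lie type \cite[\S\S2.2 and 2.5]{GLS}. For large fields, it says that $k_\fp=k_\fq$ and that $\varphi$ is the restriction of an isogeny between the adjoint groups over $\overline{\F_p}$. This includes the isomorphisms between types $B_n$ and $C_n$ in characteristic $2$. Now apply (T2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:escape}}

We may assume that $H\ne G_I$. By (F1), the index of $H$ is then as large as we wish, provided that $C$ is large.

Consider the primes $\fp\in I$ at which the projection of $H$ is a proper subgroup of $G_\fp$. Let $I_1$ consist of those for which Case \ref{it:struct} of Lemma \ref{lem:subgroups} holds, and let $I_2$ consist of the others. A subgroup of a product of nonabelian simple groups that projects onto every factor is a product of diagonal subgroups. So the remaining primes split into sets $I_3$ and $I_4$ with two properties. First, $H$ projects onto $\prod_{\fp\in I_4}S_\fp$. Second, for each $\fq\in I_3$ there is $\fp\in I_4$ such that the image of $H$ in $S_\fp\times S_\fq$ is the graph of an isomorphism.

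Since $G_{I_4}$ is perfect, $H$ projects onto $G_{I_4}$. Writing $N_i$ for the total degree of the primes in $I_i$, we obtain
\[
N:=N_1+N_2+N_3\gg\log[G_I:H].
\]
Let $\ell=2\lfloor\alpha\log[G_I:H]\rfloor$, where $0<\alpha<1$ is a small constant, and let $Y=X^\ell\cap\pi_I^{-1}(H)$. We claim that
\begin{equation}\label{eq:H}
\Pr(\gamma_\ell\in Y)\le e^{-c_0\ell/2}.
\end{equation}

Suppose first that $N_2+N_3\ge N/2$. By Lemmas \ref{lem:subgroups} and \ref{lem:iso}, $\tau_I(H)$ lies in a subring of $\cR_I$ of codimension at least $N_2/2+N_3$. Indeed, the conditions at the primes of $I_2$ involve disjoint coordinates, and the condition at $\fq\in I_3$ determines a coordinate at $\fq$ from a coordinate at a prime of $I_4$. If $\alpha$ is small, Proposition \ref{prop:trace} gives \eqref{eq:H}.

Suppose now that $N_1\ge N/2$. For some $j$, the primes of $I_1$ belonging to $\cO_j$ have total degree at least $N/(2s)$. Choose monomials $f_1,\dots,f_r$ that form a basis for the polynomial functions of degree at most $D$ on the generic fiber of $\G_j$. They also span these functions on the fiber at every large prime. So, for $y_1,\dots,y_r\in Y$, the determinant $\det(f_u(y_v))$ lies in every prime of $I_1$ belonging to $\cO_j$. It also lies in $\cO_j^{\le m}$ with $m=O(\ell)$. If $\alpha$ is small, (H2) forces it to vanish. Thus $f_1,\dots,f_r$ are linearly dependent on $Y$, which means that $Y$ projects into a proper subvariety of $\G_j$ of bounded degree. Since $\ell$ is large, Theorem \ref{thm:BB} gives \eqref{eq:H}.

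By the symmetry of $X$, for every $g\in G_I$,
\[
\Pr\bigl(\pi_I(\gamma_{\ell/2})\in gH\bigr)^2\le\Pr\bigl(\pi_I(\gamma_\ell)\in H\bigr)\le e^{-c_0\ell/2}.
\]
The largest probability of a left coset of $H$ does not increase with time, and $\ell/2\le\log|G_I|$. The theorem follows, with $c=\alpha c_0/4$. \qed

\section{Expansion of linear groups}

\subsection{One simple factor}

For $T\ge1$, a {\it $T$-approximate subgroup} is a finite symmetric set $A$ containing $1$ such that $A^2$ is covered by $T$ left translates of $A$. It satisfies $|A^k|\le T^{k-1}|A|$. The norm $\|\cdot\|_2$ is taken with respect to counting measure, and $\check\nu(g)=\nu(g^{-1})$. We use the following form of the Balog--Szemer\'edi--Gowers theorem.

\begin{lemma}[{\cite[\S1.4]{Tao}}]\label{lem:BSG}
Let $\nu$ be a symmetric probability measure on a finite group, and let $T\ge2$. If $\|\nu*\nu\|_2\ge T^{-1}\|\nu\|_2$, then there are a $T^{O(1)}$-approximate subgroup $A$ and an element $g$ with $|A|\le T^{O(1)}\|\nu\|_2^{-2}$ and $\nu(gA)\ge T^{-O(1)}$. The implied constants are absolute.
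\end{lemma}

Recall also that, for an irreducible unitary representation $\rho$ of a finite group $G$, Plancherel's formula gives
\begin{equation}\label{eq:planch}
\dim\rho\cdot\|\rho(\nu)\|^2\le|G|\,\|\nu\|_2^2.
\end{equation}
The next lemma is the usual argument of Bourgain and Gamburd.

\begin{lemma}\label{lem:mix}
For every $\alpha>0$ there is $k$ such that the following holds for $S=S_\fp$, when $\deg\fp$ is large in terms of $\alpha$. If a probability measure $\eta$ on $S$ gives mass at most $|S|^{-\alpha}$ to every coset of every proper subgroup, then $(\check\eta*\eta)^{*k}\le2/|S|$ pointwise.
\end{lemma}

\begin{proof}
Let $\beta>0$ be small in terms of $\alpha$. The measures $(\check\eta*\eta)^{*2^i}$ satisfy the same hypothesis as $\eta$, and their norms lie between $|S|^{-1/2}$ and $1$. So one of them, say $\theta$, with $i\le1/\beta$, satisfies $\|\theta*\theta\|_2\ge|S|^{-\beta}\|\theta\|_2$. Let $A$ be given by Lemma \ref{lem:BSG}. The hypothesis implies that $A$ generates $S$ and that $|A|\ge|S|^{\alpha/2}$. Since $|A^3|\le|S|^{O(\beta)}|A|$, (F3) forces $A^3=S$. Hence
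\[
\|\theta\|_2^2\le|S|^{-1+O(\beta)}\le|S|^{-1+\kappa/2}.
\]
By (F1) and \eqref{eq:planch}, $\theta$ has norm at most $|S|^{-\kappa/4}$ on the functions of mean zero. Therefore $\theta^{*r}\le2/|S|$ for $r\ge4/\kappa$. This bound persists under further convolution.
\end{proof}

\begin{lemma}\label{lem:collision}
Let $\nu_1,\nu_2$ be probability measures on $S=S_\fp$, where $\fp$ is large, and let $x$ be uniformly distributed in $S$. Then
\[
\mathbb E\,\|\nu_1*\delta_x*\nu_2\|_2^2\le|S|^{-1}+\|\nu_1\|_2^2\bigl(\|\nu_2\|_2^2+|S|^{-\kappa}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\rho$ be a nontrivial irreducible representation, with character $\chi$. Schur's orthogonality relations give
\[
\mathbb E\,\|\rho(\nu_1)\rho(x)\rho(\nu_2)\|_{HS}^2
=\|\rho(\nu_1)\|_{HS}^2\,\frac{\|\rho(\nu_2)\|_{HS}^2}{\chi(1)}.
\]
The last fraction equals $\sum_{y,y'}\nu_2(y)\nu_2(y')\chi(y^{-1}y')/\chi(1)$. By (F2), it is at most $\|\nu_2\|_2^2+|S|^{-\kappa}$. Now sum over $\rho$, using Plancherel's formula.
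\end{proof}

\subsection{Products of simple groups}

The regular tree and the use of entropy in the next proof come from \cite{BGS,Va}, and the use of approximate homomorphisms comes from \cite{Va}. Lemmas \ref{lem:mix} and \ref{lem:collision} replace the assumptions made there on the subgroups of the factors. The factors may be isomorphic to one another.

\begin{prop}\label{prop:product}
Let $c,\delta>0$, and let $S=S_1\times\dots\times S_r$ be a product of groups $S_\fp$, where all the degrees $\deg\fp$ are large in terms of $c$ and $\delta$. Let $\nu$ be a probability measure on $S$ such that
\begin{equation}\label{eq:nc}
\nu(gH)\le[S:H]^{-c}\qquad(g\in S,\ H\le S).
\end{equation}
If $A$ is an $|S|^\delta$-approximate subgroup with $\nu(A)\ge|S|^{-\delta}$, then $|A|\ge|S|^{1-O(\delta)}$. The implied constant may depend on $c$, but not on $\delta$ or $r$.
\end{prop}

\begin{proof}
Put $w_i=\log|S_i|$, $w(J)=\sum_{i\in J}w_i$, and $w=\log|S|$. Since the factors are large, we may assume that $\sum_i\log(6+6w_i)\le\delta w$.

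{\it Step 1: a random element with flat coordinates.}
Start with $\nu$ conditioned on $A$. Suppose that, for some index $i$ not yet used, the $i$-th coordinate lies in a coset of a proper subgroup $H_i<S_i$ with probability greater than $[S_i:H_i]^{-c/2}$. Then condition on this event, and repeat. Let $\eta$ be the final measure and $J_0$ the set of indices used. By \eqref{eq:nc},
\[
e^{-\delta w}\prod_{i\in J_0}[S_i:H_i]^{-c/2}\le\prod_{i\in J_0}[S_i:H_i]^{-c},
\]
so $w(J_0)=O(\delta w)$ by (F1). We project away the coordinates in $J_0$. This preserves \eqref{eq:nc} and does not increase $|A|$. We keep the notation, and the value of $w$. By Lemma \ref{lem:mix}, there is $k=O(1)$ such that a random element $x\in A^{2k}$ with law $(\check\eta*\eta)^{*k}$ satisfies $\Pr(x_i=u)\le2/|S_i|$ for all $i$ and all $u\in S_i$.

{\it Step 2: a large projection.}
View $A$ as the set of leaves of the tree formed by its initial segments $(a_1,\dots,a_i)$. We prune this tree, starting from the last level. At level $i$, choose $D_i$ to maximize $D_i$ times the number of vertices of level $i-1$ with at least $D_i$ children. Keep only those vertices, each with exactly $D_i$ children. Comparison with the harmonic series shows that at least a fraction $1/(1+w_i)$ of the leaves survives. We end with $A'\subseteq A$ whose tree has constant branching $D_i$ at level $i$. With $d_i=\log D_i$, we have
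\begin{equation}\label{eq:tree}
\log|A|\le\sum_id_i+\delta w.
\end{equation}
Let $J=\{i:d_i>(1-\kappa/4)w_i\}$, let $M$ be its complement, and put $S_J=\prod_{i\in J}S_i$. For $i\in J$, any three subsets of $S_i$ of size $D_i$ have product $S_i$, by (F1) and Gowers' trick \cite{NP}. Choosing three paths in the tree, one level at a time, we see that $A^3$ projects onto $S_J$.

Let $y,y'$ be uniform in $A'$, with $x,y,y'$ independent, and write $\mathsf H$ for Shannon entropy. The chain rule gives
\[
\log|A^{2k+2}|\ge\mathsf H(yxy'\mid x)\ge\sum_i\mathsf H\bigl(y_ix_iy_i'\mid x,y_{<i},y'_{<i}\bigr).
\]
Given $y_{<i}$ and $y'_{<i}$, the coordinates $y_i$ and $y'_i$ are independent, and each is uniform on a set of size $D_i$. The entropy of a measure $\theta$ is at least $-\log\|\theta\|_2^2$. By Jensen's inequality, Step 1, and Lemma \ref{lem:collision}, the $i$-th term is therefore at least
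\[
-\log\bigl(2(e^{-w_i}+e^{-2d_i}+e^{-d_i-\kappa w_i})\bigr)
\ge d_i+\min\{w_i-d_i,\,d_i,\,\kappa w_i\}-\log6.
\]
The minimum is nonnegative, and for $i\in M$ it is at least $\kappa d_i/4$. Since $\log|A^{2k+2}|\le\log|A|+O(\delta w)$, it follows from \eqref{eq:tree} that $\sum_{i\in M}d_i=O(\delta w)$. Hence
\begin{equation}\label{eq:size}
|A|\le|S_J|\,e^{O(\delta w)}.
\end{equation}
It remains to prove that $w(M)=O(\delta w)$, since then $|A^3|\ge|S_J|\ge e^{w-O(\delta w)}$.

{\it Step 3: elements of the kernel have small support.}
Write $a_J$ for the projection of $a$ to $S_J$, and let $Z=\{z\in A^{11}:z_J=1\}$. We have $|Z||S_J|\le|A^{14}|$, so $|Z|\le e^{O(\delta w)}$ by \eqref{eq:size}. Let $z\in A^9$ with $z_J=1$, and put $\supp z=\{i:z_i\ne1\}$. All conjugates of $z$ by elements of $A$ lie in $Z$, so $A$ is covered by $|Z|$ cosets of the centralizer of $z$. By (F1), this centralizer has index at least $e^{\kappa w(\supp z)}$. Using \eqref{eq:nc}, we conclude that
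\begin{equation}\label{eq:supp}
w(\supp z)=O(\delta w)\qquad(z\in A^9,\ z_J=1).
\end{equation}

{\it Step 4: $A$ is close to the graph of a homomorphism.}
Choose a section $\psi:S_J\to A^3$ of the projection. For $i\in M$, let $\epsilon_i$ be the probability that $\psi_i(u)\psi_i(v)\ne\psi_i(uv)$, where $u,v$ are independent and uniform in $S_J$. By \eqref{eq:supp}, $\sum_{i\in M}\epsilon_iw_i=O(\delta w)$.

A map between finite groups that is multiplicative on all but a fraction $\epsilon$ of the pairs agrees with a homomorphism on all but a fraction $O(\epsilon)$ of the points, with an absolute constant \cite{BCLR}. Let $\varphi_i:S_J\to S_i$ be a homomorphism obtained in this way from $\psi_i$.

Fix $a\in A$. For $u\in S_J$, the element $z=a\psi(u)\psi(a_Ju)^{-1}$ satisfies \eqref{eq:supp}. If $z_i=1$, and $\psi_i$ agrees with $\varphi_i$ at both $u$ and $a_Ju$, then $a_i=\varphi_i(a_J)$. Averaging over $u$, we find that the set
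\[
M(a)=\{i\in M:a_i=\varphi_i(a_J)\}
\]
satisfies $w(M(a))\ge w(M)-O(\delta w)$.

There are at most $2^r\le e^{\delta w}$ possibilities for $M(a)$. So some value $M'$ is taken on a subset of $A$ of $\nu$-measure at least $e^{-2\delta w}$. This subset lies in the subgroup
\[
\{g\in S:g_i=\varphi_i(g_J)\text{ for all }i\in M'\},
\]
whose index is $e^{w(M')}$. By \eqref{eq:nc}, $w(M')\le2\delta w/c$. Thus $w(M)=O(\delta w)$.
\end{proof}

We can now prove expansion in the setting of \S\ref{sec:setup}. The extra quotient $Q$ will account for finitely many bad primes.

\begin{theorem}\label{thm:SA}
Let $\Gamma\le\prod_j\G_j(\cO_j)$ be a finitely generated group with strong approximation, and let $Q$ be a finite quotient of $\Gamma$. Then the images of $\Gamma$ in $Q\times G_I$, where $I$ ranges over all finite sets of primes, form a family of expanders.
\end{theorem}

\begin{proof}
Choose $X$ as in Theorem \ref{thm:escape}, and let $\beta>0$ be a small constant. Let $I$ be a nonempty set of primes that are large in terms of $\beta$, and put $S=\prod_{\fp\in I}S_\fp$. Let $\nu_i$ be the image in $S$ of the law of $\gamma_{n_i}$, where $n_i=2^i\lceil\log|G_I|\rceil$. By Theorem \ref{thm:escape}, every translate of $\nu_i$ satisfies \eqref{eq:nc}.

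For some $i\le1/\beta$ we have $\|\nu_{i+1}\|_2\ge|S|^{-\beta}\|\nu_i\|_2$. Lemma \ref{lem:BSG} and Proposition \ref{prop:product} then give $\|\nu_i\|_2^2\le|S|^{-1+O(\beta)}$. The centers of the groups $G_\fp$ have bounded order. So we can fix $\beta$, and then a finite set $P$ of primes, such that for every nonempty $I$ disjoint from $P$ there is $i=O(1)$ with
\begin{equation}\label{eq:flat}
\|\nu_i\|_2^2\le|G_I|^{-1+\kappa/2}.
\end{equation}

Enlarge $P$ so that $|S_\fp|>|Q|$ for all $\fp\notin P$, and let $Q'$ be the image of $\Gamma$ in $Q\times G_P$. Let $I$ be disjoint from $P$. The kernel of $\Gamma\to Q$ maps onto a normal subgroup of $G_P\times G_I$ of index at most $|Q|$, and such a subgroup contains $G_I$. Hence $\Gamma$ maps onto $Q'\times G_I$. Every group in the statement is a quotient of one of these groups.

Let $\rho$ be a nontrivial irreducible representation of $Q'\times G_I$. After shrinking $I$, we may assume that $\rho$ is nontrivial on $G_\fp$ for all $\fp\in I$. Then $\dim\rho\ge|G_I|^\kappa$ by (F1). Only finitely many sets $I$ satisfy $|G_I|^{\kappa/4}\le|Q'|$, and we may ignore them, because each Cayley graph is connected. Pushing a measure forward does not decrease its $\ell^2$-norm. So, for the other sets $I$, \eqref{eq:planch} and \eqref{eq:flat} give
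\[
\|\rho(\mu)\|^{2n_i}\le|Q'|\,|G_I|^{-\kappa/2}\le|G_I|^{-\kappa/4}.
\]
Since $n_i=O(\log|G_I|)$, the norm $\|\rho(\mu)\|$ is bounded away from $1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We use two theorems of Pink, which hold in every characteristic. Let $F$ be a finite product of global function fields, and let $\mathbf A$ be an adjoint group over $F$ with connected, absolutely simple fibers. Let $\overline\Gamma\le\mathbf A(F)$ be finitely generated and Zariski dense in each fiber.
\begin{enumerate}
\item By \cite[Theorem 3.6]{P1}, these data have a {\it minimal quasi-model}. It consists of a subring $E=\prod_jK_j$ of $F$, which is a product of fields over which $F$ is finite, an adjoint group $\mathbf H$ over $E$ with connected, absolutely simple fibers, and an isogeny $\mathbf H\times_EF\to\mathbf A$ that maps a subgroup $\Delta\le\mathbf H(E)$ isomorphically onto $\overline\Gamma$.
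\item Let $\widetilde{\mathbf H}$ be the simply connected cover of $\mathbf H$. By \cite[Theorem 0.2]{P2}, the group generated by the lifts to $\widetilde{\mathbf H}(E)$ of the commutators of $\Delta$ has open closure in $\widetilde{\mathbf H}(\mathbb A_E^\Sigma)$. Here $\mathbb A_E^\Sigma$ is the ring of adeles away from a suitable finite set $\Sigma$ of places.
\end{enumerate}

Let $\mathbf G$ be the identity component of the Zariski closure of $\Gamma$, and let $\Gamma^\circ=\Gamma\cap\mathbf G(K)$. If $\mathbf G$ is trivial, then $\Gamma$ is finite and the theorem is clear. Otherwise, choose a finite extension $K'/K$ that splits $\mathbf G$. The simple factors of the adjoint group of $\mathbf G$ form a group $\mathbf A$ over a product $F$ of copies of $K'$. We apply the results above to the image $\overline\Gamma$ of $\Gamma^\circ$.

Let $\widetilde\Delta$ be the preimage of $\Delta$ in $\widetilde{\mathbf H}(E)$. The map $\widetilde{\mathbf H}(E)\to\mathbf H(E)$ has finite kernel, and its cokernel is abelian of finite exponent. Since $\Delta$ is finitely generated, $\widetilde\Delta$ maps onto a subgroup of finite index in $\Delta$, and is finitely generated too. Its closure in $\widetilde{\mathbf H}(\mathbb A_E^\Sigma)$ is open.

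Lift the isogeny to the simply connected covers, and compose it with the covering map onto $\mathbf G$. This gives a homomorphism
\[
\Psi:\widetilde{\mathbf H}(E)\to\mathbf G(K').
\]
The entries of $\Psi(x)$ are polynomials over $K'$ in the images of the entries of $x$ under finitely many embeddings $K_j\to K'$. Both $\Psi(\widetilde\Delta)$ and $\Gamma^\circ$ have finite index in the product of $\Gamma^\circ$ with the finite center of $\mathbf G(K')$. So there is a normal subgroup $\Gamma_0$ of finite index in $\Gamma$ that is contained, with finite index, in $\Psi(\widetilde\Delta)$. Put $\Lambda=\widetilde\Delta\cap\Psi^{-1}(\Gamma_0)$.

The group $\Lambda$ has finite index in $\widetilde\Delta$, so it is finitely generated and its adelic closure is open. After enlarging $\Sigma$, the fibers of $\widetilde{\mathbf H}$ extend to group schemes $\G_j$ as in \S\ref{sec:setup}, and $\Lambda$ is a subgroup of $\prod_j\G_j(\cO_j)$ with strong approximation.

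For all but finitely many places $\fP$ of $K'$, the coefficients of $\Psi$ are integral at $\fP$, and the places of the fields $K_j$ below $\fP$ are outside $\Sigma$. For such $\fP$ and for $x\in\Lambda$, the reduction of $\Psi(x)$ modulo $\fP$ depends only on the reductions of $x$ at the primes below $\fP$. Let $\ff_0$ be the product of the maximal ideals of $\cO$ lying below the exceptional places, and let $Q$ be the image of $\Gamma_0=\Psi(\Lambda)$ in $\GL_d(\cO/\ff_0)$. For every square-free $\ff$, the reduction of $\Gamma_0$ modulo $\ff$ is then a quotient of the image of $\Lambda$ in some $Q\times G_I$. By Theorem \ref{thm:SA}, these reductions form a family of expanders.

It remains to pass from $\Gamma_0$ to $\Gamma$. Let $f$ be a unit vector of mean zero on the reduction of $\Gamma$ modulo $\ff$, and suppose that $f$ is almost invariant under a fixed generating set of $\Gamma$. Then $f$ is almost invariant under a fixed generating set of $\Gamma_0$. By the previous paragraph, applied to each $\Gamma_0$-orbit, $f$ is close to its projection $f_0$ onto the $\Gamma_0$-invariant functions. Thus $f_0$ is an almost invariant vector, of norm close to $1$, in a representation of the fixed finite group $\Gamma/\Gamma_0$ that has no nonzero invariant vectors. This is impossible once the error is below a threshold independent of $\ff$, and the theorem follows. \qed

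\end{document}
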